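\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\E{\mathcal E}
\def\P{\mathcal P}
\def\R{\mathbb R}
\def\G{\Gamma}

\title{The least-perimeter partition of the sphere into five equal areas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The shortest way to divide the plane into regions of equal area is the honeycomb, as Hales proved in \cite{H1}. On the sphere the answer depends on the number $N$ of regions, and a partition into congruent regular polygons meeting in threes exists only for $N=2,3,4,6,12$. Fejes T\'oth \cite{FT} showed that these are optimal among convex partitions. Convexity was removed by Bernstein \cite{Be} for $N=2$, by Masters \cite{Ma} for $N=3$, by Engelstein \cite{En} for $N=4$ and by Hales \cite{H2} for $N=12$.

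The other values of $N$ are called \emph{irregular}. In \cite{H2} Hales gives them as his reason for studying the problem, because they may shed light on Kelvin's problem, whose best known solution has two types of cells. Cox and Flikkema \cite{CF} computed candidate minimizers for $N\le32$, and their candidate for $N=5$ is a triangular prism. To our knowledge no irregular case has been settled. We settle the first one, $N=5$.

This case also lies just beyond the theory of multiple bubbles. The results of Milman and Neeman \cite{MN}, and the recent preprints \cite{S1,S2,Xu}, concern at most $n+2$ chambers on $S^n$. On $S^2$ this means four chambers, a case due to Lawlor \cite{La}. The results closest to ours are those of Paolini, Tamagnini and Tortorelli \cite{PTa,PTo} on four equal areas in the plane.

\medskip

A \emph{partition} of the unit sphere $S^2$ is here a family $\E=\{\E(h)\}_{h=1}^5$ of sets of finite perimeter, called \emph{chambers}, which are pairwise disjoint and cover $S^2$ up to null sets. Chambers may be disconnected or empty, and sets differing by a null set are identified. The perimeter of $\E$ is
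\[
P(\E)=\frac12\sum_{h=1}^5P(\E(h)).
\]

To describe the minimizer, let $z$ be a stereographic coordinate with $z=0$ at the north pole and $|z|=1$ on the equator. Take the geodesic equilateral triangle with angles of $120^\circ$ centered at the north pole. For $R\in(0,\pi/2)$, let $T_R$ be its image under the dilation $z\mapsto rz$ that puts the vertices at distance $R$ from the pole. The sides of $T_R$ are circular arcs which still meet at $120^\circ$. Reflect $T_R$ through the equator, and join each vertex to its mirror image along a meridian. The result is a partition $\P_R$ into two triangles and three congruent quadrilaterals, which we call a \emph{symmetric prism}.

The area of $T_R$ is continuous and strictly increasing in $R$. It tends to $0$ as $R\to0$ and equals $\pi$ when $\cos R=1/3$. Hence there is exactly one $R_0$ for which all five areas equal $4\pi/5$. We set $\P=\P_{R_0}$.

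\begin{theorem}\label{main}
If $\E$ is a partition of $S^2$ into five chambers of equal area, then
\[
P(\E)\ge P(\P),
\]
with equality if and only if $\E$ coincides with $\P$ up to a rotation and a relabeling. More generally, every partition $\E$ satisfies
\begin{equation}\label{strong}
P(\E)+\frac7{10}\sum_{h=1}^5\Big||\E(h)|-\frac{4\pi}5\Big|\ge P(\P),
\end{equation}
with the same cases of equality.
\end{theorem}

\begin{remark}
With $c=\cos R$, the sides of $T_R$ have curvature and length
\[
\kappa=\frac{3c-1}{2\sqrt3\,\sin R},\qquad \ell=\frac2{\sqrt{1+\kappa^2}}\arccos\frac{\sqrt3\,(1+c)}4,
\]
and $|T_R|=\pi-3\kappa\ell$. This gives $R_0\approx62.92^\circ$, $\kappa\approx0.119$ and $P(\P)\approx13.430$. In particular, six of the nine edges of $\P$ are curved. The bound of Fejes T\'oth, which is exact in the regular cases, has the value $13.22$ for $N=5$, so an inequality calibrated on regular polygons cannot identify $\P$. These values are not used in the proofs.
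\end{remark}

\begin{remark}
The constant in \eqref{strong} is close to optimal. The partition with a single nonempty chamber shows that $7/10$ cannot be replaced by $2/3$.
\end{remark}

The same argument describes the minimizers for an open set of areas.

\begin{theorem}\label{near}
Let $m_1+\dots+m_5=4\pi$ and
\begin{equation}\label{hypm}
\sum_{h=1}^5\Big|m_h-\frac{4\pi}5\Big|\le\frac1{100}.
\end{equation}
Then every partition of least perimeter among those with $|\E(h)|=m_h$ is the image of a symmetric prism under a M\"obius transformation. In particular its chambers are connected.
\end{theorem}

\subsection{Outline of the argument}
The main difficulty is that a chamber could have many components. Our argument resembles the scheme by which Caroccia \cite[Chapter 3]{Ca} and Caroccia and Maggi \cite{CM} prove the stability of the honeycomb. It has three parts.
\begin{itemize}
\item[(i)] Select a minimizer of a penalized problem, as in \cite{CL}, which can be compared with competitors that violate the area constraints.
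\item[(ii)] Write the excess of perimeter as a sum of deficits of single chambers, in which the terms linear in the areas cancel.
\item[(iii)] Obtain rigidity by reflecting chambers across their edges.
\end{itemize}
In those works the minimizer is already known, and the penalization is used close to it. Here it must be used globally and with an explicit constant. A small constant rules out small components, while a large one is needed to enforce the area constraints. We show that the value in \eqref{strong} does both. In (iii), reflections are replaced by inversions in circles.

Several ingredients come from elsewhere. Hales removes small components by deleting edges in \cite{H1,H2}. Quinn \cite{Qu} and Engelstein \cite{En} estimate components by the isoperimetric inequality and pressures by the Gauss--Bonnet formula. The M\"obius geometry of two-dimensional foams is developed in \cite{Mk,Ep,MN}, and inversions are applied to planar clusters in \cite{Wi,PTo}.

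\medskip

Section \ref{sec2} collects the properties of minimizing partitions that we need. In Section \ref{sec3} we prove that minimizers of the penalized problem have connected chambers with the prescribed areas. Section \ref{sec4} determines their shape, and Section \ref{sec5} contains the proofs of the two theorems.

\section{Minimizing partitions of the sphere}\label{sec2}

Throughout the paper we set
\[
A=\frac{4\pi}5,\qquad I(t)=\sqrt{t(4\pi-t)}\quad(0\le t\le4\pi).
\]
The function $I$ is concave, $I(t)=I(4\pi-t)$ and $I(A)=2A$. The isoperimetric inequality on $S^2$ states that
\begin{equation}\label{iso}
P(E)\ge I(|E|)
\end{equation}
for every set $E$ of finite perimeter.

\subsection{Regularity}
A partition is \emph{minimizing} if it has the least perimeter among the partitions with the same areas. The following result is due to Morgan \cite[Theorem 2.3 and Corollary 3.3]{Mo}. See also \cite[Proposition 2.5]{Qu} and \cite[Section 2]{En}. Curvatures are signed so that a cap smaller than a hemisphere has positively curved boundary.

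\begin{theorem}\label{reg}
The boundary $\G$ of a minimizing partition $\E$ is a finite union of circles and circular arcs, called \emph{edges}, each of which separates two different chambers. Edges meet only at their end-points, in threes and at angles of $120^\circ$. There are numbers $p_h$, called \emph{pressures}, such that every edge between $\E(h)$ and $\E(k)$ has geodesic curvature $p_h-p_k$ as a part of the boundary of $\E(h)$.
\end{theorem}

The components of $S^2\setminus\G$ are called \emph{faces}. Each chamber is a union of faces, and its perimeter is the sum of their perimeters.

\subsection{Caps and M\"obius transformations}
On $\R^3\times\R$ we consider the Lorentz form
\[
\langle(c,p),(c',p')\rangle=c\cdot c'-pp'.
\]
If $w=(c,p)$ and $\langle w,w\rangle=1$, then
\[
D(w)=\{x\in S^2: c\cdot x>p\}
\]
is an open cap whose boundary has curvature $p$. Every open cap arises from exactly one such $w$. A Lorentz transformation $L$ preserving the time orientation induces a M\"obius transformation of $S^2$, which maps $D(w)$ onto $D(Lw)$. M\"obius transformations are allowed to reverse orientation.

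\subsection{Technical lemmas}
In the next two lemmas $\E$ is a minimizing partition in which each of the five chambers is a single face.

\begin{lemma}\label{vectors}
There are $v_1,\dots,v_5\in\R^3\times\R$ with the following property. If an edge separates $\E(h)$ from $\E(k)$, then
\[
\langle v_h-v_k,v_h-v_k\rangle=1,
\]
the edge lies on $\partial D(v_h-v_k)$, and along the edge $\E(h)$ is on the side of $D(v_h-v_k)$.
\end{lemma}

\begin{proof}
Cross an edge from $\E(h)$ to $\E(k)$ at a point $x$. Let $\nu$ be the unit normal pointing out of $\E(h)$ and let $\kappa=p_h-p_k$. The circle containing the edge bounds, on the side of $\E(h)$, the cap $D(w)$ with
\[
w=(\kappa x-\nu,\kappa).
\]
Thus $w$ does not depend on the crossing point, and it changes sign when the crossing is reversed.

Along a small loop around a vertex, the three normals add up to zero, and so do the three curvatures. Hence the three vectors $w$ add up to zero. Since $S^2$ is simply connected, the vectors $w$ add up to zero along every closed path transversal to $\G$. We define $v_h$ as their sum along any such path from the face $\E(h)$ to the face $\E(5)$.
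\end{proof}

The proof of the next lemma is the usual sliding argument; compare \cite[Lemma 2.11]{Qu}.

\begin{lemma}\label{prism}
The chambers of $\E$ are topological discs. Two of them are triangles with disjoint closures. The other three are quadrilaterals, each adjacent to all the remaining chambers.
\end{lemma}

\begin{proof}
We use the following observation twice. Suppose that $\G$ is moved continuously, keeping its length and all the areas fixed, up to a first time at which it is no longer embedded. The limit partition is again minimizing. However, either two of its arcs overlap, so that its perimeter is strictly smaller, or at least four arcs issue from one point, against Theorem \ref{reg}. So no such motion exists.

\medskip
\noindent\emph{Step one: $\G$ is connected.} Otherwise a simple closed curve contained in one face separates $\G$ into two nonempty parts. Move one part by rotations, together with the faces it encloses, until it first touches the other. This is a motion of the excluded kind. Hence $\G$ is connected and all faces are discs.

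\medskip
\noindent\emph{Step two: two faces share at most one edge.} Suppose that the faces $F$ and $F'$ share two edges $\sigma$ and $\sigma'$. Orient both edges so that $F$ is on their left. By Lemma \ref{vectors} they lie on the same oriented circle $C$.

There is a simple closed curve in $F\cup F'\cup\sigma\cup\sigma'$ that crosses each of the two edges once. It bounds a disc $U$ such that $\sigma$ enters $U$ and $\sigma'$ leaves $U$. Rotate all the vertices and edges contained in $U$ about the axis of $C$, in the direction of $C$. Then $\sigma$ becomes longer and $\sigma'$ becomes shorter by the same amount, so the length of $\G$ is unchanged.

Every face other than $F$ and $F'$ is either fixed or moved rigidly. The angles of $F$ and $F'$ and the total curvatures of their boundaries do not change, so neither do their areas, by the Gauss--Bonnet formula. The graph ceases to be embedded at the latest when $\sigma'$ shrinks to a point. This is again an excluded motion.

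\medskip
\noindent\emph{Step three: conclusion.} A connected trivalent graph with five faces has nine edges, by Euler's formula. By step two, exactly nine of the ten pairs of faces are adjacent, each along one edge. The two faces in the remaining pair have three sides each, and the others have four. The two triangles have no common vertex, since faces meeting at a vertex are adjacent.
\end{proof}

\section{A penalized problem}\label{sec3}

We fix $m=(m_1,\dots,m_5)$ as in Theorem \ref{near}. For a partition $\E$ with areas $a_h=|\E(h)|$ we set
\[
e_m(\E)=\frac12\sum_{h=1}^5|a_h-m_h|,\qquad e(\E)=\frac12\sum_{h=1}^5|a_h-A|,
\]
and
\[
J_m(\E)=P(\E)+\frac75\,e_m(\E).
\]
By \eqref{hypm} we have $|e_m-e|\le1/200$. Since the areas add up to $4\pi$,
\begin{equation}\label{excess}
e(\E)=\sum_{h=1}^5(a_h-A)_+=\sum_{h=1}^5(A-a_h)_+ .
\end{equation}
By compactness and lower semicontinuity, $J_m$ attains its minimum among all partitions. \emph{In this section $\E$ is a minimizer of $J_m$}, and we write $e=e(\E)$. The penalization depends only on the areas, so $\E$ is a minimizing partition and Theorem \ref{reg} applies to it.

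\subsection{Two comparison estimates}

\begin{lemma}\label{upper}
One has $2P(\E)+\frac{14}5\,e-8\pi<1.8$.
\end{lemma}

\begin{proof}
Take a geodesic equilateral triangle with angles $3\pi/5$ centered at the north pole, and its mirror image through the equator. Join corresponding vertices by meridians. The triangles have area $A$, so all five chambers of this partition $\mathcal G$ have area $A$.

The sides of the triangles have length $\arccos(2-\sqrt5)$, and their circumradius $R$ satisfies $\cos R=\cot\frac\pi3\cot\frac{3\pi}{10}$. Therefore
\[
P(\mathcal G)=6\arccos(2-\sqrt5)+6\arcsin\Big(\cot\frac\pi3\cot\frac{3\pi}{10}\Big)<6\,(1.80912+0.43287)<13.452.
\]
It follows that
\[
P(\E)+\frac75\,e\le J_m(\E)+0.007\le J_m(\mathcal G)+0.007<13.466 .
\]
Finally, $2\cdot13.466-8\pi<1.8$.
\end{proof}

\begin{lemma}\label{faces}
Every face of $\E$ has area larger than $3/8$.
\end{lemma}

\begin{proof}
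Let $F\subset\E(h)$ be a face of area $\alpha$. For $k\ne h$, let $\ell_k$ be the total length of the edges between $F$ and $\E(k)$. Remove $F$ from $\E(h)$ and add it to $\E(k)$. This lowers the perimeter by $\ell_k$ and raises $e_m$ by at most $\alpha$. By minimality, $\ell_k\le\frac75\alpha$.

However many sides $F$ has, there are only four choices of $k$. Hence, by \eqref{iso},
\[
I(\alpha)\le P(F)=\sum_{k\ne h}\ell_k\le\frac{28}5\,\alpha .
\]
Squaring gives $\alpha\ge4\pi/32.36>3/8$.
\end{proof}

\subsection{The chambers are connected}

\begin{proposition}\label{connected}
Each of the five chambers of $\E$ is a single face, and $e<0.7$.
\end{proposition}

\begin{proof}
\emph{Step one: the deficit of a chamber.} Set
\[
\psi(t)=\frac75\,|t-A|-\frac34\,(t-A)-2A,\qquad g=I+\psi,\qquad \delta_h=P(\E(h))+\psi(a_h).
\]
The linear terms cancel when we sum over $h$, and $10A=8\pi$. So Lemma \ref{upper} reads
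\begin{equation}\label{budget}
\sum_{h=1}^5\delta_h<1.8.
\end{equation}
The function $g$ is concave on $[0,A]$ and on $[A,5A]$, and
\[
g(0)=\frac{3A}{20},\qquad g(A)=0,\qquad g(5A)=\frac{12A}{20}.
\]
By \eqref{iso} we thus have
\begin{equation}\label{deficit}
\delta_h\ge g(a_h)\ge\frac3{20}\,|a_h-A|\ge0 .
\end{equation}

\medskip
\noindent\emph{Step two: no chamber has two faces.} Suppose that $\E(h)$ has at least two faces. Split it into one face and the union of the others. By Lemma \ref{faces} both parts have area larger than $3/8$. By \eqref{iso} and the concavity of $I$,
\[
\delta_h\ge f(a_h),\qquad\text{where }f(t)=I(3/8)+I(t-3/8)+\psi(t).
\]
The function $f$ is concave on $[3/4,A]$ and on $[A,5A]$. From $I(3/8)>2.138$, $I(A-3/8)>4.722$ and $2A<5.027$ we get
\[
f(3/4)>3,\qquad f(A)>1.83,\qquad f(5A)>5 .
\]
Hence $\delta_h>1.83$. As all the deficits are nonnegative, this contradicts \eqref{budget}.

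\medskip
\noindent\emph{Step three: the bound on $e$.} The function $u\mapsto g(A+u)$ is concave on $[0,4A]$ and vanishes at $0$, so it is subadditive. By \eqref{excess} and \eqref{deficit}, the chambers with $a_h>A$ contribute at least $g(A+e)$ to \eqref{budget}, and the others contribute at least $3e/20$. Therefore
\[
g(A+e)+\frac3{20}\,e<1.8 .
\]
The left-hand side is a concave function of $e\in[0,4A]$. It equals $(\sqrt6-6/5)A>3$ at $e=A$, and $6A/5>3$ at $e=4A$. Thus $e<A$. In particular no chamber is empty, and by step two each chamber is a single face.

Since $e<A$, we may also use the subadditivity of $u\mapsto g(A-u)$ on $[0,A]$. This gives
\[
I(A+e)+I(A-e)-4A+\frac{14}5\,e=g(A+e)+g(A-e)<1.8 .
\]
The left-hand side is concave on $[0,A]$ and exceeds $3$ at $e=A$. At $e=0.7$ it exceeds
\[
5.482+4.415-10.054+1.96=1.803 .
\]
Hence $e<0.7$.
\end{proof}

\subsection{The area constraints are satisfied}

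\begin{proposition}\label{exact}
One has $|\E(h)|=m_h$ for every $h$.
\end{proposition}

\begin{proof}
By Proposition \ref{connected}, Lemma \ref{prism} applies to $\E$. We relabel the chambers, together with the numbers $m_h$, so that $p_1\ge\dots\ge p_5$.

\medskip
\noindent\emph{Step one: $p_1-p_5<7/5$.} Let $n_h\in\{3,4\}$ be the number of sides of $\E(h)$. Let $\ell_{hk}$ be the length of the edge between $\E(h)$ and $\E(k)$, or zero if there is none. All exterior angles equal $\pi/3$, so the Gauss--Bonnet formula gives
\begin{equation}\label{GB}
\sum_{k\ne h}\ell_{hk}(p_h-p_k)=q_h+(A-a_h),\qquad q_h=2\pi-\frac{n_h\pi}3-A .
\end{equation}
Here $q_h=\pi/5$ for the two triangles and $q_h=-2\pi/15$ for the three quadrilaterals.

For $1\le j\le4$, let $U_j=\E(1)\cup\dots\cup\E(j)$, and sum \eqref{GB} over $h\le j$. The edges inside $U_j$ cancel, and on the remaining ones $p_h-p_k\ge p_j-p_{j+1}$. Using \eqref{excess}, we find
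\begin{equation}\label{gap}
(p_j-p_{j+1})\,P(U_j)\le\sum_{h\le j<k}\ell_{hk}(p_h-p_k)\le\sum_{h\le j}q_h+e .
\end{equation}
For $j=1,2,3,4$, the sum $\sum_{h\le j}q_h$ is at most
\[
\frac\pi5,\qquad\frac{2\pi}5,\qquad\frac{4\pi}{15},\qquad\frac{2\pi}{15},
\]
respectively. These four numbers add up to $\pi$.

Moreover $\big||U_j|-jA\big|\le e<0.7$, so $|U_j|$ lies between $A-0.7$ and $4\pi-(A-0.7)$. By \eqref{iso}, $P(U_j)\ge I(A-0.7)>4.41$. Dividing \eqref{gap} by $P(U_j)$ and summing over $j$, we obtain
\[
p_1-p_5\le\frac{\pi+2.8}{4.41}<1.35 .
\]

\medskip
\noindent\emph{Step two: conclusion.} If the statement fails, there are $h$ and $k$ with $a_h<m_h$ and $a_k>m_k$. We transfer a small area $t>0$ from $\E(k)$ to $\E(h)$ by deforming the interior of their common edge. If they are the two triangles, we deform two edges of one quadrilateral instead, keeping the area of the quadrilateral fixed.

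In both cases the perimeter changes by $(p_h-p_k)t+o(t)$, while $e_m$ decreases by $t$. By step one, $J_m$ decreases for small $t$. This contradicts the minimality of $\E$.
\end{proof}

\section{The geometry of prisms}\label{sec4}

\begin{proposition}\label{mobius}
Let $\E$ be a minimizing partition in which each of the five chambers is a single face. Then, up to relabeling, $\E=\mu(\P_R)$ for some $R\in(0,\pi/2)$ and some M\"obius transformation $\mu$.
\end{proposition}

\begin{proof}
By Lemma \ref{prism}, we may assume that $\E(1),\E(2),\E(3)$ are the quadrilaterals and $\E(4),\E(5)$ are the triangles. We use only the angles of $\E$ and the conclusions of Lemmas \ref{vectors} and \ref{prism}. These are preserved if we apply a M\"obius transformation to $\E$ and the corresponding Lorentz transformation to the vectors $v_h$. We may also add a common vector to all the $v_h$.

\medskip
\noindent\emph{Step one: normalization.} The Gram matrix of $v_1-v_3$ and $v_2-v_3$ is that of two sides of a Euclidean equilateral triangle of side one. After a translation and a Lorentz transformation preserving the time orientation, we can thus assume that
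\[
v_i=(u_i/\sqrt3,\,0),\qquad i=1,2,3,
\]
where $u_1,u_2,u_3$ are horizontal unit vectors with sum zero. The three sets
\[
L_i=\{x\in S^2:\ u_i\cdot x>u_j\cdot x\text{ for all }j\ne i\}
\]
are lunes of angle $120^\circ$, bounded by three half-meridians. The edge between $\E(i)$ and $\E(j)$ lies on the great circle containing the common side of $L_i$ and $L_j$.

\medskip
\noindent\emph{Step two: the triangles.} Let $\mathbf n$ be the north pole. Since $\langle v_4-v_i,v_4-v_i\rangle=1$ for $i=1,2,3$, we have
\[
v_4=(\zeta\mathbf n,\,\tau),\qquad \zeta^2-\tau^2=\frac23 .
\]
The Lorentz boosts in the $(\zeta,\tau)$-plane fix $v_1,v_2,v_3$ and act on $S^2$ as the dilations $z\mapsto rz$. One of them takes $v_4$ to $(\pm\sqrt{2/3}\,\mathbf n,0)$.

After this dilation, $\E(4)$ is a disc bounded by three geodesic arcs, with interior angles of $120^\circ$. It is therefore convex, and equals the intersection of the three hemispheres $D(v_4-v_i)$. Now $v_1,\dots,v_4$ are the vertices of a regular tetrahedron in $\R^3\times\{0\}$. So this intersection is the equilateral geodesic triangle with angles of $120^\circ$ centered at $\pm\mathbf n$. Its vertices lie on the three half-meridians, and its side adjacent to $\E(i)$ lies in $\overline{L_i}$.

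Undoing the dilation, we see that $\E(4)$ is a dilate of this triangle. The same holds for $\E(5)$. Each triangle contains the pole at which it is centered, so the two are centered at opposite poles.

\medskip
\noindent\emph{Step three: the remaining edges.} The edge between $\E(i)$ and $\E(j)$ starts at the vertex of $\E(4)$ on the half-meridian between $L_i$ and $L_j$. It follows that half-meridian away from $\E(4)$ until it meets $\overline{\E(5)}$, at the corresponding vertex. Thus
\[
\E(i)=L_i\setminus\big(\overline{\E(4)}\cup\overline{\E(5)}\big),\qquad i=1,2,3.
\]
A last dilation makes the two triangles mirror images of each other through the equator. Their closures are disjoint, so their common circumradius $R$ is less than $\pi/2$. The partition is now a rotated copy of $\P_R$.
\end{proof}

\begin{proposition}\label{rigid}
If $\mu$ is a M\"obius transformation and the five chambers of $\mu(\P_R)$ have the same area, then $\mu$ is an isometry.
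\end{proposition}

\begin{proof}
Let $C_0$ be the equator, and let $C_1,C_2,C_3$ be the great circles containing the meridian edges of $\P_R$. The reflection in $C_0$ exchanges the two triangles. The reflection in each of $C_1,C_2,C_3$ exchanges two quadrilaterals. In every case the two chambers lie on opposite sides of the circle. Therefore the inversion $\iota$ in $\mu(C_j)$ exchanges two chambers of $\mu(\P_R)$ lying on opposite sides of $\mu(C_j)$.

Suppose that $\mu(C_j)$ is not a great circle. In a suitable stereographic coordinate it is the circle $|z|=\rho$ with $\rho<1$, and $\iota(z)=\rho^2/\bar z$. In the metric $2|dz|/(1+|z|^2)$ of the sphere, $\iota$ multiplies lengths by
\[
\frac{\rho^2(1+|z|^2)}{|z|^2+\rho^4},
\]
which is larger than $1$ whenever $|z|<\rho$. The chamber contained in $\{|z|<\rho\}$ then has strictly smaller area than its image, a contradiction.

So all four circles $\mu(C_j)$ are great circles. The images of the poles lie on both $\mu(C_1)$ and $\mu(C_2)$, and hence are antipodal. After composing with a rotation we may assume that $\mu$ fixes both poles, so that $\mu(z)=\lambda z$ or $\mu(z)=\lambda\bar z$. Since $\mu(C_0)$ is a great circle, $|\lambda|=1$.
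\end{proof}

\section{Proof of Theorem \ref{main} and Theorem \ref{near}}\label{sec5}

\begin{proof}[Proof of Theorem \ref{near}]
Let $\E$ have the least perimeter among the partitions with areas $m$, and let $\mathcal F$ be a minimizer of $J_m$. By Proposition \ref{exact}, $\mathcal F$ has areas $m$. Hence
\[
J_m(\E)=P(\E)\le P(\mathcal F)=J_m(\mathcal F),
\]
and $\E$ also minimizes $J_m$. We conclude by Propositions \ref{connected} and \ref{mobius}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $m=(A,\dots,A)$, so that $J_m$ is the left-hand side of \eqref{strong}, and let $\E$ be any minimizer of $J_m$. By Propositions \ref{connected} and \ref{exact}, the chambers of $\E$ are single faces of area $A$. By Proposition \ref{mobius}, $\E=\mu(\P_R)$ up to relabeling, and by Proposition \ref{rigid}, $\mu$ is an isometry. Then $|T_R|=A$, that is, $R=R_0$.

Since $\P$ has a plane of symmetry, we can take $\mu$ to be a rotation. Thus the minimum of $J_m$ is $P(\P)$, and it is attained exactly by the rotated and relabeled copies of $\P$. This proves \eqref{strong} and its cases of equality. The first assertion is the special case of equal areas.
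\end{proof}

\section{Final remarks}

Two questions are left open. The first is the case of five arbitrary areas. Proposition \ref{mobius} holds for all areas, so it would be enough to prove that the chambers are connected in order to conclude that every minimizer is a M\"obius image of a symmetric prism. We have done so only under \eqref{hypm}.

The second is the next irregular case, $N=7$, where the candidate is a pentagonal prism. There the inequality \eqref{iso} loses too much for step two of Proposition \ref{connected}. Moreover, connected chambers no longer determine the combinatorial type, so a finer deficit, sensitive to the number of sides, would be needed.

\begin{thebibliography}{99}

\bibitem{Be} F. Bernstein, \emph{\"Uber die isoperimetrische Eigenschaft des Kreises auf der Kugeloberfl\"ache und in der Ebene}, Math. Ann. 60 (1905), 117--136.

\bibitem{Ca} M. Caroccia, \emph{On the isoperimetric properties of planar $N$-clusters}, Ph.D. thesis, University of Pisa, arXiv:1601.07116.

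\bibitem{CM} M. Caroccia and F. Maggi, \emph{A sharp quantitative version of Hales' isoperimetric honeycomb theorem}, J. Math. Pures Appl. 106 (2016), 935--956.

\bibitem{CL} M. Cicalese and G. P. Leonardi, \emph{A selection principle for the sharp quantitative isoperimetric inequality}, Arch. Ration. Mech. Anal. 206 (2012), 617--643.

\bibitem{CF} S. J. Cox and E. Flikkema, \emph{The minimal perimeter for $N$ confined deformable bubbles of equal area}, Electron. J. Combin. 17 (2010), R45.

\bibitem{En} M. Engelstein, \emph{The least-perimeter partition of a sphere into four equal areas}, Discrete Comput. Geom. 44 (2010), 645--653.

\bibitem{Ep} D. Eppstein, \emph{A M\"obius-invariant power diagram and its applications to soap bubbles and planar Lombardi drawing}, Discrete Comput. Geom. 52 (2014), 515--550.

\bibitem{FT} L. Fejes T\'oth, \emph{\"Uber das k\"urzeste Kurvennetz, das eine Kugeloberfl\"ache in fl\"achengleiche konvexe Teile zerlegt}, Mat. Term.-tud. \'Ertesit\H{o} 62 (1943), 349--354.

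\bibitem{H1} T. C. Hales, \emph{The honeycomb conjecture}, Discrete Comput. Geom. 25 (2001), 1--22.

\bibitem{H2} T. C. Hales, \emph{The honeycomb problem on the sphere}, arXiv:math/0211234.

\bibitem{La} G. R. Lawlor, \emph{Perimeter-minimizing triple bubbles in the plane and the 2-sphere}, Anal. Geom. Metr. Spaces 7 (2019), 45--61.

\bibitem{Ma} J. D. Masters, \emph{The perimeter-minimizing enclosure of two areas in $S^2$}, Real Anal. Exchange 22 (1996/97), 645--654.

\bibitem{MN} E. Milman and J. Neeman, \emph{The structure of isoperimetric bubbles on $\R^n$ and $S^n$}, Acta Math. 234 (2025), 71--188.

\bibitem{Mo} F. Morgan, \emph{Soap bubbles in $\R^2$ and in surfaces}, Pacific J. Math. 165 (1994), 347--361.

\bibitem{Mk} C. Moukarzel, \emph{Geometrical consequences of foam equilibrium}, Phys. Rev. E 55 (1997), 6866--6880.

\bibitem{PTa} E. Paolini and A. Tamagnini, \emph{Minimal clusters of four planar regions with the same area}, ESAIM Control Optim. Calc. Var. 24 (2018), 1303--1331.

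\bibitem{PTo} E. Paolini and V. M. Tortorelli, \emph{The quadruple planar bubble enclosing equal areas is symmetric}, Calc. Var. Partial Differential Equations 59 (2020), Paper 20.

\bibitem{Qu} C. Quinn, \emph{Least-perimeter partitions of the sphere}, Rose-Hulman Undergrad. Math. J. 8 (2007), no. 2.

\bibitem{Wi} W. Wichiramala, \emph{Proof of the planar triple bubble conjecture}, J. Reine Angew. Math. 567 (2004), 1--49.

\bibitem{Xu} Z.-F. Xu, \emph{The critical case of the spherical and Euclidean multi-bubble inequalities}, arXiv:2612.13811.

\bibitem{S1} \emph{Sullivan's multi-bubble isoperimetric conjecture and its spherical analogue}, preprint, arXiv:2612.10723.

\bibitem{S2} \emph{Spherical and Euclidean multi-bubble problem: critical case}, preprint, arXiv:2612.11573.

\end{thebibliography}
\end{document}
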